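\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\av}{\operatorname{av}}

\begin{document}
\title{Irregular Sasaki-Einstein metrics and homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

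\begin{abstract}
We show that every Sasaki-Einstein metric on an integral homology
sphere, and in particular on a standard or exotic sphere of any
dimension, is quasi-regular. This follows from a description of all
Sasaki homology spheres with a continuous symmetry other than the Reeb
flow: the cone is $\C^n$ or a hypersurface $uv+f(z)=0$. Integral
coefficients are necessary, for we also construct an irregular
Sasaki-Einstein metric on a $2$-connected $7$-manifold with
$H_3=\Z/2$.
\end{abstract}
\maketitle

\section{Introduction}

Irregular Sasaki-Einstein manifolds were discovered by Gauntlett,
Martelli, Sparks and Waldram \cite{GMSW}. Many more were found by
Futaki, Ono and Wang \cite{FOW} in the toric case, and by Mabuchi and
Nakagawa \cite{MN}, whose construction also gives non-toric ones. These
irregular examples all have positive second Betti number. Spheres, on
the other hand, carry infinitely many families of Sasaki-Einstein
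metrics in every odd dimension at least five (cf.\ \cite{BGK},
\cite{CS}, \cite{LST}), and all the known ones are quasi-regular.

\medskip
Let $S$ be a compact connected Sasaki manifold of dimension
$2n-1\geqq3$ with Reeb field $\xi$. It is \emph{quasi-regular} if all
orbits of $\xi$ are closed, and \emph{irregular} otherwise. The K\"ahler
cone of $S$, completed by a vertex $o$, is a normal affine variety
$X=\operatorname{Spec}R$ of dimension $n$ (see \cite{BG}, \cite{CS}). A
compact torus of automorphisms containing the Reeb flow complexifies to
an algebraic torus $\T$ acting effectively on $X$. The weight
decomposition $R=\bigoplus_mR_m$ satisfies $R_0=\C$, and
$\langle m,\xi\rangle>0$ for all other weights. The vectors $\xi$ with
this property form the \emph{Reeb cone}, on which we put
$$
\vol(\xi):=\lim_{\varepsilon\to+0}\varepsilon^n
\sum_m e^{-\varepsilon\langle m,\xi\rangle}\dim R_m.
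$$
When $X$ is Gorenstein, $A(\xi)$ denotes the weight of a homogeneous
generator of its canonical module. The Reeb field of an Einstein metric
is determined by the following:

\begin{Fact}[\cite{MSY}; see also {\cite[Theorems 1.3 and 1.5]{LX}}]
\label{fact:min}
If $S$ is Einstein, then $\xi$ minimizes $A^n\vol$ on the Reeb cone of
every torus acting on $X$ whose Lie algebra contains $\xi$.
\end{Fact}

We are concerned with the following question:

\begin{Question}\label{q}
Is there an irregular Sasaki-Einstein metric on a sphere, or more
generally on a homology sphere?
\end{Question}

For $S^5$ this was asked by Collins and Sz\'ekelyhidi \cite{CS}.
S\"uss \cite{Su} showed that the answer is negative for all rational
homology $5$-spheres. He used the structure theory of torus actions of
complexity one, which also describes the Sasaki structures on
$S^{2n-1}$ with an $(n-1)$-torus of symmetries. For $n\geqq4$ this
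theory does not reach Question~\ref{q}, because irregularity provides
only a $2$-torus. The purpose of this paper is to answer the question
for spheres of all dimensions:

\begin{Theorem}\label{thm:1}
Every Sasaki-Einstein structure on a compact manifold with the integral
homology of a sphere is quasi-regular.
\end{Theorem}

We deduce this from a result in which no curvature condition appears.

\begin{Theorem}\label{thm:2}
Let $S$ be a compact Sasaki manifold with the integral homology of
$S^{2n-1}$, and suppose that $\dim\T\geqq2$, as is the case when $S$ is
irregular. Then $X$ is isomorphic to $\C^n$ or to a hypersurface
\begin{equation}\label{eq:normal}
u_1v_1+\dots+u_kv_k+f_0(z_1,\dots,z_l)=0,\qquad k\geqq1,
\end{equation}
in $\C^{n+1}$. In both cases $\T$ acts diagonally. In the second case
the equation has a $\T$-weight, and the weight of each $z_i$ is a
positive rational multiple of it.
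\end{Theorem}

In contrast with dimension five, rational homology is not enough:

\begin{Theorem}\label{thm:3}
There is an irregular Sasaki-Einstein structure on a compact
$2$-connected $7$-manifold $S$ with $H_3(S;\Z)\cong\Z/2$. Its Reeb field
has exactly four closed orbits.
\end{Theorem}

\begin{Remark}
The link of an isolated hypersurface singularity bounds its Milnor
fiber, which is parallelizable. Hence by Theorem~\ref{thm:2}, an exotic
sphere that bounds no parallelizable manifold has no irregular Sasaki
structure at all. We do not know whether an analogue of
Theorem~\ref{thm:3} holds in dimensions above seven.
\end{Remark}

For Theorem~\ref{thm:2}, we consider the subcones
$X_1,\dots,X_r$ fixed by the circles in a $2$-torus. Integral homology
forces the attracting set of $X_j$ to look like the product of $X_j$
and a manifold along the next attracting set (Section 2). The main step
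is to turn a singularity of $X_j$ into a nonzero cohomology class of
negative weight. The Akizuki-Nakano theorem forbids such a class unless
$X_j$ sits exactly in the middle (Section 3). Then $X$ is a complete
intersection, and finally a hypersurface (Section 4).
Theorem~\ref{thm:3} is proved in Section 5.

\section{Torus actions on the cone $X$}

In Sections 2--4, $S$ is as in Theorem~\ref{thm:2}. Choose a subgroup
$\G\cong\C^*$ of $\T$ generated by a vector of the Reeb cone, and a
two-dimensional subtorus $T$ with $\G\subset T\subset\T$. The words
\emph{homogeneous} and \emph{weight} refer to $T$, and \emph{degree}
refers to $\G$.

The manifold $U:=X\setminus\{o\}$ is homotopy equivalent to $S$. The
quotient $Z:=[U/\G]$ is a projective orbifold of dimension $n-1$, with a
positive orbifold line bundle $L$ such that
$R=\bigoplus_kH^0(Z,L^k)$. The degree $k$ part of the direct image of
$\Omega^p_U$ is an extension of $\Omega_Z^{p-1}\otimes L^k$ by
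$\Omega_Z^p\otimes L^k$. The Akizuki-Nakano theorem \cite{AN} holds on
orbifolds by the harmonic theory of \cite{Ba}. Hence, for algebraic
coherent cohomology,
\begin{equation}\label{eq:AN}
H^q(U,\Omega^p_U)_k=0\qquad\text{if }k<0\text{ and }p+q<n-1.
\end{equation}

The nonzero weights of $R$ lie in an open half-plane, and we order the
rays in this half-plane counterclockwise. For a rational ray $\rho$, let
$\lambda_\rho$ be the primitive one-parameter subgroup of $T$ which
vanishes on $\rho$ and is positive on the later rays. If $\lambda_\rho$
fixes a point of $U$, then $\rho$ contains the weight of a generator of
$R$. So there are finitely many such rays $\rho_1<\dots<\rho_r$. Write
$\lambda_j:=\lambda_{\rho_j}$, let $X_j\subset X$ be its reduced fixed
locus, and put
$$
U_j:=X_j\setminus\{o\},\qquad a_j:=\dim X_j.
$$
The fixed set of a circle acting on an integral homology sphere is again
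an integral homology sphere (\cite[III.10]{Br}). Thus $U_j$ is a
connected manifold with the homology of $S^{2a_j-1}$.

Let $X_j^+$ (resp.\ $X_j^-$) be the common zero set of the homogeneous
functions whose weights come before (resp.\ after) $\rho_j$, and put
$X_{r+1}^+:=\{o\}$. Taking the limit under $\lambda_j(s)$ as $s\to0$
(resp.\ $s\to\infty$) defines retractions
$$
p_j^\pm\colon X_j^\pm\longrightarrow X_j,\qquad
U_j^\pm:=(p_j^\pm)^{-1}(U_j).
$$
The ring $\OO(X_j)$ is the ring of $\lambda_j$-invariants of
$\OO(X_j^\pm)$. In particular, on $X_j^\pm$ a function with weight in
$\rho_j$ is a pull-back by $p_j^\pm$.

For $x\in U$, the weights of the homogeneous functions not vanishing at
$x$ span a rational cone. Its first edge is some $\rho_j$, and then
$x\in U_j^+$. Hence
$$
X=X_1^+\supset X_2^+\supset\dots\supset X_{r+1}^+,\qquad
X_j^+\setminus X_{j+1}^+=U_j^+.
$$
Since $T$ acts effectively, $r\geqq2$. By Bia\l ynicki-Birula's theorem
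\cite{BB}, $U_j^+$ and $U_j^-$ are smooth, meet transversally along
$U_j$, and are bundles of affine spaces over $U_j$. Denote their fiber
dimensions by $b_j$ and $c_j$, respectively. Then $a_j+b_j+c_j=n$, and
$U_j^+$ has codimension $c_j$.

\medskip
We first determine $c_j$, by an argument familiar from Hamiltonian
circle actions (cf.\ \cite{To}). Put $V_j:=X\setminus X_{j+1}^+$, so
that $V_0=\emptyset$ and $V_r=U$. The Gysin sequence gives
$$
H^*_\G(U;\Q)=\Q[\chi]/(\chi^n),\qquad
H^*_\G(U_j;\Q)=\Q[\chi]/(\chi^{a_j}),\qquad \deg\chi=2.
$$
By the Thom isomorphism, $H^*_\G(V_j,V_{j-1};\Q)$ has one generator in
each of the degrees $2c_j,2c_j+2,\dots,2(c_j+a_j-1)$. These degrees are
even, so the long exact sequences split, and each $H^*_\G(V_j;\Q)$ is a
quotient ring of $\Q[\chi]/(\chi^n)$. It follows by induction that
\begin{equation}\label{eq:index}
c_j=a_1+\dots+a_{j-1},\qquad b_j=a_{j+1}+\dots+a_r.
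\end{equation}

Next, $b_2(Z)=1$, so $c_1(K_Z^{-1})$ is a multiple of $c_1(L)$. A
general orbit of $T/\G$, suitably parametrized, extends to an
equivariant map $\PP^1\to Z$ joining $U_1/\G$ to $U_r/\G$. The weights
of the tangent bundle of $Z$ are nonnegative at the first end,
nonpositive at the second, and not all zero. Hence $K_Z^{-1}$ has
positive degree on $\PP^1$, and is therefore positive. Kodaira vanishing
now gives $H^q(Z,L^k)=0$ for $0<q<n-1$ and all $k$. Since $X$ is normal,
we obtain:

\begin{Lemma}\label{lem:CM}
The cone $X$ is Cohen-Macaulay.
\end{Lemma}

We now use integral coefficients. Put $c_{r+1}:=n$. The group
$H^k(V_j,V_{j-1};\Z)\cong H^{k-2c_j}(U_j;\Z)$ is $\Z$ for $k=2c_j$ and
$k=2c_{j+1}-1$, and is zero otherwise. Thus the only possible
differentials in the spectral sequence of the filtration $\{V_j\}$ are
$$
\partial_j\colon\Z\cong H^{2c_{j+1}-1}(V_j,V_{j-1})\longrightarrow
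H^{2c_{j+1}}(V_{j+1},V_j)\cong\Z,\qquad 1\leqq j<r.
$$
Since $H^{2c_{j+1}}(U;\Z)=0$, we have $\partial_j=\pm1$. To interpret
this, consider the following condition:

\medskip\noindent
$(\mathrm P_j)$ There are homogeneous functions $t_1,\dots,t_{c_j}$,
with weights in $\rho_1\cup\dots\cup\rho_{j-1}$, whose common zero set
is $X_j^+$ and whose differentials are linearly independent along
$U_j^+$.

\medskip\noindent
Note that $(\mathrm P_1)$ is trivially true. Assume $(\mathrm P_j)$ for
some $j<r$, and write $a,b,c$ for $a_j,b_j,c_j$. By Lemma~\ref{lem:CM},
$t=(t_1,\dots,t_c)$ is a regular sequence. The scheme $\{t=0\}$ is then
Cohen-Macaulay and contains $U_j^+$ as a dense smooth open set, so it is
the reduced variety $X_j^+$.

Let $y=(y_1,\dots,y_a)$ be functions with weights in $\rho_j$ which
restrict to a system of parameters on $X_j$, and let $e$ be the degree
of the finite map $y\colon X_j\to\C^a$. The zero set of $(t,y)$ is
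$X_{j+1}^+$, and we have a map of pairs
$$
(t,y)\colon(V_j,V_{j-1})\longrightarrow
\bigl(\C^{c+a}\setminus\{0\},\,(\C^c\setminus\{0\})\times\C^a\bigr).
$$
It is transverse to $\{0\}\times(\C^a\setminus\{0\})$, and on the
preimage $U_j^+$ of this set it equals $y\circ p_j^+$. By naturality of
the Thom isomorphism, the generator of $H^{2(c+a)-1}$ of the target pair
pulls back to $\pm e$ times a generator. That generator also maps to a
generator of $H^{2(c+a)-1}(\C^{c+a}\setminus\{0\})$. Moreover,
$\partial_j$ is evaluation on the boundary of a small disc transverse to
$U_{j+1}^+$. Consequently the local degree $e'$ of $(t,y)$ on any such
disc is
\begin{equation}\label{eq:degree}
e'=e\,|\partial_j|,
\end{equation}
which in our situation is $e$.

Let $D$ be a small neighborhood in $U_{j+1}^+$ of a point $x$, so that
$\dim D=b$. Let $\varpi$ be a holomorphic retraction onto $D$ of a
neighborhood of $x$ in $U$. By \eqref{eq:degree}, the germ
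$(t,y,\varpi)$ at $x$ is finite of degree $e$. Hence so is
$(y,\varpi)\colon(X_j^+,x)\to\C^a\times D$. This map factors through the
irreducible germ $X_j\times D$, which itself has degree $e$ over
$\C^a\times D$. Hence we obtain:

\begin{Lemma}\label{lem:product}
Assume $(\mathrm P_j)$ with $j<r$. Then for every $x\in U_{j+1}^+$,
$$
(p_j^+,\varpi)\colon(X_j^+,x)\longrightarrow(X_j\times D,(o,x))
$$
is finite and bimeromorphic. If $X_j$ is smooth, then
$(\mathrm P_{j+1})$ holds.
\end{Lemma}

For the last assertion, take $y$ to be homogeneous coordinates on
$X_j\cong\C^a$. Then $e'=e=1$, so $(t,y)$ is a submersion along
$U_{j+1}^+$.

\section{Smoothness of the fixed cones $X_j$}

In this section, we assume that $(\mathrm P_j)$ holds with $j<r$ and
that $X_j$ is singular, and we show that $c\geqq b$. Write $F:=X_j^+$,
and let $\widetilde X_j$ be the normalization of $X_j$. On $F\cap U$,
let $J_F$ be the Jacobian ideal, which is generated by the coefficients
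of $dt_1\wedge\dots\wedge dt_c$. The dualizing sheaf $\omega_F$ is
invertible there, and the image of $\Omega_U^{a+b}$ in it is
$J_F\omega_F$.

We claim that $c\geqq1$, that $\widetilde X_j$ is Cohen-Macaulay, and
that there are $y$ as in Section 2 and a homogeneous function $h$, with
weight in $\rho_j\cup\{0\}$, satisfying
\begin{enumerate}
\item[(i)] $\deg h<\deg y_1+\dots+\deg y_a$;
\item[(ii)] $h\notin(y)\,\OO(\widetilde X_j)$;
\item[(iii)] $hJ_F\subset(y)\,\OO_F$ at every point of $U_{j+1}^+$.
\end{enumerate}
It suffices to find $h$ and $y$ in $\OO(X_j)$, since they lift to
elements of $R$ of the same weights. By faithful flatness, (iii) can be
checked in the analytic local rings.

\medskip\noindent
\emph{The case $a\geqq2$.} The variety $F$ is Cohen-Macaulay, and is
smooth outside $X_{j+1}^+$, which has codimension $a$ in $F$. Hence $F$
is normal, and so is its quotient $X_j$. The map in
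Lemma~\ref{lem:product} is therefore an isomorphism. It follows that $F$
is singular at $x$, whence $c\geqq1$. It also follows that $X_j$ is a
local complete intersection, and that $J_F=J\OO_F$ for the Jacobian
ideal $J$ of $X_j$. The canonical module $\omega$ of $X_j$ has a
homogeneous generator $\psi_0$, and $J\omega$ is the image of the
K\"ahler $a$-forms.

There is a homogeneous $\psi\in\omega\setminus J\omega$ of positive
degree. Indeed, $\psi_0\notin J\omega$ because $X_j$ is singular, so we
may take $\psi_0$ if $\deg\psi_0>0$. Otherwise, let $w$ be the least
positive degree occurring in $\OO(X_j)$. Multiplying $\psi_0$ by a power
of a function of degree $w$, we get $\psi\ne0$ with
$0<\deg\psi\leqq w$. Every K\"ahler $a$-form has degree at least
$aw>w$, so $\psi\notin J\omega$.

By local duality, $H^a_o(X_j,\OO)$ is the graded dual of $\omega$. Hence
it contains a nonzero homogeneous class of degree $-\deg\psi<0$ which is
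annihilated by $J$. Write this class as $[h/(y_1\cdots y_a)]$ for a
homogeneous system of parameters $y$. Since $X_j$ is Cohen-Macaulay,
$h\notin(y)$ and $hJ\subset(y)$. This gives (i)--(iii).

\medskip\noindent
\emph{The case $a=1$.} Here $\widetilde X_j=\operatorname{Spec}\C[\tau]$
with $\tau$ homogeneous. Since $X_j$ is not normal, neither is $F$. By
Serre's criterion, $F$ is singular along the whole of $U_{j+1}^+$, and
in particular $c\geqq1$. By Lemma~\ref{lem:product}, $F$ is locally
irreducible there, and its normalization near $x$ is a map
$$
\nu\colon\widetilde F=(\C_\tau\times D,(0,x))\longrightarrow F\subset U,
\qquad \nu^{-1}(D)=\{\tau=0\}.
$$
If $\nu$ were an immersion at a point of $\{\tau=0\}$, then $F$ would be
smooth at its image. Hence every holomorphic $(b+1)$-form on $U$ pulls
back to a form divisible by $\tau$. Therefore
$$
\tau^{-1}J_F\,\omega_F\subset\nu_*\omega_{\widetilde F}\subset\omega_F,
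$$
that is, $\tau^{-1}J_F\subset\OO_F$. For large $k$, both
$h:=\tau^{k-1}$ and $y_1:=\tau^k$ lie in $\OO(X_j)$, and they satisfy
(i)--(iii). This proves the claim.

\medskip
Now $V_j$ is covered by the $a+c$ affine open sets $\{t_i\ne0\}$ and
$\{y_i\ne0\}$. Consider the \v Cech class
$$
\delta:=\left[\frac{h\,dt_1\wedge\dots\wedge dt_c}
{t_1\cdots t_c\,y_1\cdots y_a}\right]\in H^{a+c-1}(V_j,\Omega^c_U).
$$
By (i), it has negative degree.

We show that $\delta$ extends to $U$. The obstruction to extending it to
$V_{j+1}$ lies in $H^{a+c}_{U_{j+1}^+}(V_{j+1},\Omega_U^c)$. Since
$U_{j+1}^+$ is smooth of codimension $a+c$, this group is the space of
sections of the local cohomology sheaf. The obstruction is the
generalized fraction given by the formula for $\delta$. By (iii), its
numerator lies in $(t,y)\,\Omega_U^c$ at every point of $U_{j+1}^+$, so
it vanishes. The rest $U\setminus V_{j+1}$ has codimension greater than
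$a+c$, and gives no further obstruction. Thus $\delta$ is the
restriction of a class in $H^{a+c-1}(U,\Omega_U^c)$, which we may take
to be of the same negative degree.

We next show that $\delta\ne0$. The equivariant map
$$
(t,p_j^-)\colon X_j^-\longrightarrow\C^c\times X_j
$$
is finite, because only $o$ is sent to the origin. For $x\in U_j$, the
restriction of $t$ to the fiber $(p_j^-)^{-1}(x)$ is a local isomorphism
at $x$. It is equivariant for the contracting actions of
$\lambda_j^{-1}$ on both sides, and hence is an isomorphism onto $\C^c$.
So $U_j^-\cong\C^c\times U_j$. By finiteness, the inverse isomorphism
extends to a morphism
$$
\iota\colon P:=\C^c\times\widetilde X_j\longrightarrow X.
$$
The functions $\iota^*t_i$ are the coordinates of $\C^c$, while
$\iota^*h$ and $\iota^*y_i$ come from $\widetilde X_j$. In particular,
$\iota$ maps $P\setminus\{o\}$ into $V_j$. The coefficient of
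$dt_1\wedge\dots\wedge dt_c$ in $\iota^*\delta$ is
$$
\left[\frac{h}{t_1\cdots t_c\,y_1\cdots y_a}\right]\in
H^{a+c-1}(P\setminus\{o\},\OO)\cong H^{a+c}_o(P,\OO).
$$
This is nonzero, because $P$ is Cohen-Macaulay and
$h\notin(t,y)\,\OO(P)$ by (ii).

Hence $H^{a+c-1}(U,\Omega_U^c)$ is nonzero in a negative degree. By
\eqref{eq:AN}, we have $a+2c-1\geqq n-1=a+b+c-1$, that is, $c\geqq b$.
Together with Lemma~\ref{lem:product}, this gives:

\begin{Proposition}\label{prop:key}
If $(\mathrm P_j)$ holds and $c_j<b_j$, then $X_j$ is smooth and
$(\mathrm P_{j+1})$ holds.
\end{Proposition}

\section{Sasaki-Einstein metrics on homology spheres}

In this section, we prove Theorems~\ref{thm:2} and \ref{thm:1}. By
\eqref{eq:index}, $c_i-b_i$ is strictly increasing in $i$, and $b_r=0$.
Let $j$ be the least index with $c_j\geqq b_j$. By
Proposition~\ref{prop:key} and induction, $(\mathrm P_j)$ holds, with
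functions $t=(t_1,\dots,t_{c_j})$.

We may also reverse the order of the rays, which interchanges $b_i$ and
$c_i$. Since $b_i<c_i$ for all $i>j$, we get in the same way functions
$s=(s_1,\dots,s_{b_j})$, with weights after $\rho_j$, which define
$X_j^-$. The zero set of $(t,s)$ is $X_j$, and the differentials of
these functions are independent along $U_j$. By Lemma~\ref{lem:CM},
$(t,s)$ is a regular sequence generating the ideal of $X_j$.

If $X_j$ is smooth, then so is $X$, and $X\cong\C^n$ with a diagonal
action of $\T$. We therefore assume that $X_j$ is singular.
Proposition~\ref{prop:key} for the reversed order then gives
$b_j\geqq c_j$. Hence $b_j=c_j$, and this number is positive because
$r\geqq2$.

Let $z$ be homogeneous lifts to $R$ of a minimal set of generators of
$\OO(X_j)$. Then $\C[t,z,s]\to R$ is surjective. Since $(t,s)$ is a
regular sequence, the kernel is generated by homogeneous lifts
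$f_1,\dots,f_\kappa$ of minimal generators of the ideal of $X_j$ in
$\C[z]$. Here $\kappa\geqq1$, and each $f_i$ is $\lambda_j$-invariant.
The variables $t$, $z$ and $s$ have negative, zero and positive
$\lambda_j$-weights, respectively. So a monomial of $f_i$ involves some
$t$ if and only if it involves some $s$. It follows that no $f_i$ has a
linear term, and that
$$
\{t=0\}\cong X_j\times\C^{b_j}
$$
as schemes. At a point $(o,s)$ with $s\ne0$, this scheme is cut out in
the manifold $U$ by a regular sequence. Hence $X_j$ is a complete
intersection, and so $X\subset\C^{n+\kappa}$ is a complete intersection
of codimension $\kappa$.

We show that $\kappa=1$ (compare the description of derivations in
\cite{Ke}). The critical locus $C$ of
$f=(f_1,\dots,f_\kappa)\colon\C^{n+\kappa}\to\C^\kappa$ is
$\G$-invariant and meets $X$ only at the origin. Thus $f|_C$ is finite,
and $\dim C\leqq\kappa-1$ by Sard's theorem. So the maximal minors of
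$df$ generate an ideal of the largest possible codimension $n+1$. By the
exactness of the Buchsbaum-Rim complex (\cite[Theorem A2.10]{Ei}), the
kernel of $df$ is generated by vectors whose entries are, up to sign,
such minors or zero. These entries vanish to order at least $\kappa$ at
the origin. But the kernel contains the nonzero linear vector field
generating $\lambda_j$. Hence $\kappa=1$.

Now embed $X$ in $\C^{n+1}$ so that the whole torus $\T$ acts
diagonally. The equation $f$ has a $\T$-weight $d$. By the equivariant
splitting lemma, we may write
$$
f=Q(w)+f_0(z),
$$
where $Q$ is a nondegenerate quadratic form, and $f_0$ has order at
least three. The coordinate change is polynomial, because the weight
spaces are finite dimensional.

We argue as in \cite{Sa}. Let $\zeta\in\operatorname{Lie}\T$ satisfy
$\langle d,\zeta\rangle=0$, and let $\zeta_i$ be its weight on $z_i$.
Then $\sum\zeta_iz_i\,\partial f_0/\partial z_i=0$. The partial
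derivatives of $f_0$ form a regular sequence, so $\zeta_iz_i$ lies in
the ideal they generate. This ideal contains no nonzero linear form, and
hence $\zeta_i=0$. Thus the weight of each $z_i$ is a rational multiple
of $d$, necessarily a positive one.

Finally, $Q$ pairs the variables of weight $m$ with those of weight
$d-m$. After moving the variables of weight $d/2$ into $f_0$, we get
\eqref{eq:normal}, and $k\geqq1$ because $\dim\T\geqq2$. This proves
Theorem~\ref{thm:2}.

\medskip
Suppose now that $S$ is an irregular Sasaki-Einstein homology sphere.
The closure of the Reeb flow has dimension at least two, so
Theorem~\ref{thm:2} applies. If $X=\C^n$, then on the diagonal torus
$$
A^n\vol=\frac{(\xi_1+\dots+\xi_n)^n}{\xi_1\cdots\xi_n},
$$
and Fact~\ref{fact:min} gives $\xi_1=\dots=\xi_n$.

If $X$ is given by \eqref{eq:normal}, let $q_id$ be the weight of $z_i$.
Then $\T$ is contained in a torus acting on $X$, whose Lie algebra has
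coordinates $(\theta_0,\theta_1,\dots,\theta_k)$ such that $u_i$, $v_i$
and $z_i$ have weights $\theta_0+\theta_i$, $\theta_0-\theta_i$ and
$2q_i\theta_0$, respectively. We have
$$
A=2\theta_0\Bigl(k-1+\sum_{i=1}^lq_i\Bigr),\qquad
\vol=\frac{2\theta_0}
{\prod_{i=1}^k(\theta_0^2-\theta_i^2)\prod_{i=1}^l(2q_i\theta_0)}.
$$
Fact~\ref{fact:min} gives $\theta_1=\dots=\theta_k=0$.

In both cases the weights of $\xi$ on the coordinates are
commensurable, so all orbits of $\xi$ are closed. This contradiction
proves Theorem~\ref{thm:1}.

\section{Examples}

In this section, we show that both cases of Theorem~\ref{thm:2} occur
for Einstein metrics, and we prove Theorem~\ref{thm:3}.

\begin{Example}
The round sphere has the cone $\C^n$. For coprime $p,q\geqq2$, the link
of $uv+z_1^p+z_2^q=0$ is $S^5$. It is Sasaki-Einstein when $2p>q$ and
$2q>p$ (\cite{CS}). Its Reeb cone is two-dimensional, so it also has
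irregular Sasaki structures, none of which is Einstein.
\end{Example}

\begin{Example}\label{ex:main}
Let $T=(\C^*)^2$ act on $\C^*\times\C^3$ so that the coordinates
$u,x,y,z$ have weights $(0,-1)$, $(3,0)$, $(4,0)$, $(5,0)$. Define
\begin{gather*}
u\alpha=xz-y^2,\qquad u\beta=yz-x^3,\qquad u\gamma=x^2y-z^2,\\
u^2v=3x^2yz-x^5-xy^3-z^3.
\end{gather*}
The functions $\alpha,\beta,\gamma,v$ have weights $(8,1)$, $(9,1)$,
$(10,1)$, $(15,2)$. We put
$$
R:=\C[u,x,y,z,\alpha,\beta,\gamma,v]\subset\C[u^{\pm1},x,y,z],\qquad
X:=\operatorname{Spec}R.
$$
This is the extended symbolic Rees algebra of the curve
$(t^3,t^4,t^5)$, a ring well known in commutative algebra (cf.\
\cite{HU}, \cite{GGK}). We shall show that the link of $X$ has the
properties stated in Theorem~\ref{thm:3}.
\end{Example}

\medskip\noindent
\emph{The singularity.} Direct substitution gives
\begin{gather*}
x\gamma+y\beta+z\alpha=0,\quad y\gamma+z\beta+x^2\alpha=0,\quad
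uv=x^2\beta+xy\alpha+z\gamma,\\
xv=\alpha\gamma-\beta^2,\quad yv=\beta\gamma-x\alpha^2,\quad
zv=x\alpha\beta-\gamma^2.
\end{gather*}
By these six relations and the three defining $\alpha,\beta,\gamma$, the
ring $R/(u,x,\alpha,v)$ is spanned by $1,y,z,\beta,\gamma,y\gamma$. The
map $(u,x,\alpha,v)\colon X\to\C^4$ has degree
$(3\cdot8\cdot15)/(3\cdot4\cdot5)=6$. Hence $R$ is free of rank six over
$\C[u,x,\alpha,v]$, and in particular is Cohen-Macaulay.

In the notation of Section 2, there are four fixed cones $X_j$: the
$u$-axis, the curve $(x,y,z)=(t^3,t^4,t^5)$, the $\alpha$-axis and the
$v$-axis. Along each $U_j$, the Jacobian matrix of the nine relations
has rank four. Every orbit closure in $U$ meets some $U_j$, so $U$ is
smooth and $X$ is normal.

On $\{x\ne0\}$, the variety $X$ is the hypersurface
$u(x\beta-y\alpha)=y^3-x^4$. Thus the divisor $\{u=0\}$ is reduced and
irreducible, and $u,x,\alpha,\beta$ are local coordinates at its general
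point. The order along it of a weighted homogeneous polynomial in
$x,y,z$ is the multiplicity at the point
$$
p_0:=[1:1:1]\in\PP:=\PP(3,4,5).
$$
It follows that $\alpha$ is a prime element of $R$, and so is every
irreducible weighted homogeneous polynomial not vanishing at $p_0$.
Moreover, $u^{-2}du\wedge dx\wedge dy\wedge dz$ is a nowhere vanishing
form on $U$. Its weight $(12,1)$ is positive on the Reeb cone, so $X$
has a rational Gorenstein singularity.

The group $\pi_1(U\setminus\{u=0\})=\Z$ is generated by a meridian of
$\{u=0\}$, and hence $U$ is simply connected. Each $U_j$ is $\C^*$ and
$c_j=j-1$, so the spectral sequence of Section 2 and formula
\eqref{eq:degree} apply. They give $\partial_1=\pm1$. The function $x$
has degree $3$ on $X_2$. On the slice $\{\alpha=1,\ v=0\}$ transverse to
$U_3^+$, the ideal $(u,x)$ is $(y^2,\beta^3)$ in the coordinates
$y,\beta$. Hence $\partial_2=\pm6/3=\pm2$. Thus $H^2=H^3=0$ and
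$H^4=\Z/2$, so the link is $2$-connected with $H_3=\Z/2$.

\medskip\noindent
\emph{The Reeb field.} For $f$ of weight $(d,k)$, write
$|f|:=\langle(d,k),\xi\rangle$. The Reeb vectors with $A(\xi)=4$ and
their volumes are given by
$$
|f|=\frac{4(d-\theta k)}{12-\theta},\quad 0<\theta<\frac{15}2,\qquad
\vol(\xi)=\frac{6}{|u|\,|x|\,|\alpha|\,|v|}.
$$
The volume is critical when
$$
\theta^3+5\theta^2-192\theta+720=0.
$$
This equation has a root with $5.1<\theta<5.2$, and we fix the
corresponding $\xi$. Since $\theta$ is an algebraic integer but not an
integer, it is irrational. So $\xi$ is irregular, and its closed orbits
are the four circles coming from the $U_j$. We have
\begin{equation}\label{eq:numbers}
2.9<|u|<3.1,\quad |x|>1.7,\quad |z|>2.8,\quad |\alpha|>1.6,\quad
|v|>2.7.
\end{equation}

\medskip\noindent
\emph{The stability condition.} Given a $T$-invariant valuation $w$,
choose a homogeneous basis $B$ of $R$ adapted to $w$, and put
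$$
\av(w):=\lim_{\varepsilon\to+0}
\frac{\varepsilon\sum_{f\in B}w(f)e^{-\varepsilon|f|}}
{\sum_{f\in B}e^{-\varepsilon|f|}}.
$$
We use the same notation for other graded domains, and for other
functions on an adapted basis. Let $A(w)$ denote the log discrepancy.

A nontrivial $T$-equivariant special degeneration of $X$ has central
fiber $\operatorname{Spec}\operatorname{gr}_wR$ for a $T$-invariant
divisorial valuation $w$. Its Futaki invariant is a positive multiple of
$A(w)-\av(w)$ (see \cite[\S2]{LX}, \cite[\S2]{LWX}). Hence the existence
theorem of Collins and Sz\'ekelyhidi gives:

\begin{Fact}[{\cite[Theorem 1.1]{CS}}]\label{fact:CS}
Suppose that $\av(w)\leqq A(w)$ for all $T$-invariant divisorial
valuations $w$ centered at $o$, with equality only for those given by
one-parameter subgroups of $T$. Then the link of $X$ has a
Sasaki-Einstein structure with Reeb field $\xi$.
\end{Fact}

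Since $\xi$ is critical, the average of the weight $(d,k)$ is $(12,1)$.
So equality holds for one-parameter subgroups, and twisting $w$ by one
of them does not change $A(w)-\av(w)$. After a rational twist, we may
assume that $w(u)=0$ and $\min\{w(x),w(y),w(z)\}=0$. Then $w$ is either
trivial, or is induced by a divisorial valuation $\mu$, of the same log
discrepancy, over one of the orbifold charts $\{x=1\}$, $\{y=1\}$,
$\{z=1\}$ of $\PP$. Here an element of $R$ is evaluated by setting
$u=1$. It remains to prove that $\av(\mu)<A(\mu)$.

We use the flag method of Abban and Zhuang \cite{AZ} (see \cite{MW} for
a weighted version). Take a point $p$ in the center of $\mu$, a general
one if the center is a curve. Let $E$ be either a curve through $p$
which is smooth there, or the exceptional curve of a weighted blow-up of
$p$. In the second case, work in a smooth orbifold chart of the blow-up.
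Let $q\in E$ be a point of the center of $\mu$, with $q=p$ in the first
case.

For homogeneous $f$, put $j(f):=\ord_Ef$. Let $i(f)$ be the local
intersection number at $q$ of $E$ with the remaining part of the divisor
of $f$. By inversion of adjunction, $E$ plus $1/i(f)$ times that part is
log canonical at $q$ whenever $i(f)>0$. Hence
$$
\mu(f)\leqq\mu(E)\,j(f)+\bigl(A(\mu)-A(E)\mu(E)\bigr)\,i(f),
$$
and both coefficients are nonnegative. Summing over a basis adapted both
to $\mu$ and to the lexicographic valuation $(j,i)$, we see that it
suffices to find $E$ with
\begin{equation}\label{eq:goal}
\av(j)<A(E),\qquad\av(i)<1.
\end{equation}

Averages will be computed by the following three rules.

\smallskip\noindent
(a) If $\varphi$ is a homogeneous prime element, then
$\av(\ord_\varphi)=1/|\varphi|$, by summing a geometric series.

\smallskip\noindent
(b) For a hypersurface ring $\C[w_1,\dots,w_N]/(\Phi)$ with an
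additional grading $j$, the Hilbert series gives
$\av(j)=\sum_\nu j(w_\nu)/|w_\nu|-j(\Phi)/|\Phi|$.

\smallskip\noindent
(c) The averages of $j$ and $i$ do not change on passing to a subring of
the same volume, because they grow at most linearly with the weight and
the omitted values have density zero. Nor do they change on restricting
the weights to a sublattice of finite index, because multiplication by
fixed elements embeds the parts belonging to the cosets into one
another.

\medskip\noindent
\emph{Case 1: $p$ is not a vertex of $\PP$, and is not on
$\{xz=y^2\}$.} Take $E=\{\varphi=0\}$ through $p$, where $\varphi$ is
$x$, $y$, $z$, or $y^2-\lambda xz$ with $\lambda\ne0,1$. Then
$\av(j)=1/|\varphi|<1$. The average of $i$ may be computed in
$R/(\varphi)$, where
$$
\av(d)=12-\frac{12-\theta}4<10.3.
$$
For the three coordinate lines, B\'ezout's theorem gives
$i\leqq5d/60$, so that $\av(i)<1$.

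For $\varphi=y^2-\lambda xz$, it gives $i\leqq2d/15$. The sequence
$\varphi,u,\alpha,v$ is a system of parameters, and comparing volumes
shows that $R/(\varphi)$ is free of rank $16$ over $\C[u,\alpha,v]$.
Counting monomials, we find that its part of weight $(d,k)$ has
dimension
$$
\tfrac{16}{15}\min\{d/8,\ 2d-15k\}+O(1).
$$
The values of $i$ on an adapted basis of this part are distinct integers
in $[0,2d/15]$. So their mean is at most $d/15+(8k-d)_++O(1)$. On the
monomial $u^{n_1}\alpha^{n_2}v^{n_3}$ we have $8k-d=n_3-8n_1$, whose
positive part has average $|u|/\bigl(|v|(|u|+8|v|)\bigr)<0.05$. Hence
$\av(i)<10.3/15+0.05<1$.

\medskip\noindent
\emph{Case 2: $p$ is on $\{xz=y^2\}$, and $p\ne p_0,\,[0:0:1]$.} Take
this curve as $E$, so that $\av(j)=1/|\alpha|<1$. The substitution
$$
(x,y,z,\beta,\gamma,v)=
(\sigma^2,\sigma\tau,\tau^2,\sigma\eta,-\tau\eta,-\eta^2)
$$
identifies $R/(\alpha)$ with the part of integral weights in
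$\C[u,\sigma,\tau,\eta]/(u\eta-\tau^3+\sigma^5)$. In the latter ring,
$i$ is the order along the prime element $\tau$ if $p=[1:0:0]$, and
otherwise along a prime element $\tau^3-\lambda\sigma^5$ with
$\lambda\ne0,1$. Hence $\av(i)\leqq1/|\tau|=2/|z|<1$.

\medskip\noindent
\emph{Case 3: $p=p_0$.} Take the ordinary blow-up, so that $A(E)=2$.
Then $j=k+\ord_u$, and $\av(j)=1+1/|u|<2$. The substitution
$$
(x,y,z,\beta,\gamma)=(t^3,t^4,t^5,t\eta,-t^2(\alpha+\eta))
$$
shows that the normalization of $R/(u)$ is
$\C[t,\alpha,\eta,v]/(tv+\alpha^2+\alpha\eta+\eta^2)$. The point $q$
corresponds to a linear form $\ell$ in $\alpha,\eta$, and
$|\ell|=|\alpha|$. If $\ell$ does not divide
$\alpha^2+\alpha\eta+\eta^2$, then $\ell$ is prime and
$\av(i)=1/|\alpha|<1$. Otherwise the equation reads $tv+\ell\ell'=0$,
and $i$ is the grading in which $\ell,v$ have degree one and $t,\ell'$
have degree zero. Then (b) gives $\av(i)=1/(2|\alpha|)+1/|v|<1$.

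\medskip\noindent
\emph{Case 4: $p=[0:0:1]$.} Blow up with $j(x)=2$ and $j(y)=1$, so that
$A(E)=3$. Put $u=\sigma^3$, $z=\sigma^2\tau$ and $y=\sigma\eta$. The
initial forms of $\beta,\gamma,v$ become $\tau\eta$, $-\sigma\tau^2$,
$-\tau^3$. Hence the initial forms of the eight generators generate a
subring $R'$ of both $\operatorname{gr}_jR$ and
$$
\Lambda:=\C[\sigma,\tau,\eta,x,\alpha]/(\sigma\alpha-\tau x+\eta^2).
$$
The part of $\Lambda$ with integral weights is finite and birational
over $R'$. Its volume is
$$
\frac13\cdot\frac{2}{|\sigma|\,|\tau|\,|x|\,|\alpha|}
=\frac6{|u|\,|x|\,|\alpha|\,|v|},
$$
which is the volume of $\operatorname{gr}_jR$. By (c), we may compute in
$\Lambda$, and (b) gives $\av(j)=2/|x|+2/|\alpha|<3$.

The number $i(f)$ is the multiplicity, in the initial form of $f$, of
one of the factors $y$, $x$, $x-y^2$ or $x-\lambda y^2$ with
$\lambda\ne0,1$. These correspond to the prime elements $\eta$, $x$,
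$\alpha$ and $\tau x-\lambda\eta^2$ of $\Lambda$. Since $|\eta|=4/3$,
rule (a) and \eqref{eq:numbers} give $\av(i)<1$.

\medskip\noindent
\emph{Case 5: $p=[0:1:0]$.} Blow up with $j(x)=3$ and $j(z)=1$, so that
$A(E)=4$. Put $u=\sigma^2$, $y=\sigma\tau$ and $z=\sigma\eta$. The
initial forms of $\alpha,\beta,\gamma$ become $-\tau^2$, $\tau\eta$,
$-\eta^2$, and we are led to
$$
\Lambda:=\C[\sigma,\tau,\eta,x,v]/(\sigma v+\tau^3x+\eta^3).
$$
Its part with integral weights is again finite and birational over the
ring generated by the initial forms, and has volume
$\frac12\cdot3/(|\sigma|\,|\tau|\,|x|\,|v|)=\vol(\xi)$. As in Case 4, we
get $\av(j)=3/|x|+3/|v|<4$.

Here $i$ is the order along one of the prime elements $\eta$, $x$, $v$
and $\tau^3x-\lambda\eta^3$ with $\lambda\ne0,-1$. Since
$|\eta|=(20-2\theta)/(12-\theta)>1$, we again have $\av(i)<1$.

\medskip
Thus \eqref{eq:goal} holds in every case. By Fact~\ref{fact:CS}, the
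link of $X$ has a Sasaki-Einstein structure with the irregular Reeb
field $\xi$. This completes the proof of Theorem~\ref{thm:3}.

\end{document}
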